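# Viscosity solutions of the special Lagrangian equation are locally Lipschitz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous viscosity solution of the special Lagrangian equation is locally Lipschitz, in every dimension and for every phase. This answers a question of Mooney and Savin, and the regularity is optimal. The phase may vary arbitrarily in any interval of length less than π, and π is sharp. In dimension three we also prove that the gradient has bounded variation and that the solution is analytic outside a closed null set. Further results are the sharp small-height threshold at phase zero, a gradient estimate for rough critical phases, and an interior area estimate in all dimensions.

## 1. Introduction

Let $n\ge2$. For a real symmetric $n\times n$ matrix $A$, put
$$F(A)=\sum_j\arctan\lambda_j(A),\qquad V(A)=\sqrt{\det(I+A^2)}.$$
Then $F$ is odd and increasing, and $\det(I+iA)=V(A)e^{iF(A)}$. We write $A[\xi]=\langle A\xi,\xi\rangle$, and $|A|$ is the Hilbert–Schmidt norm. Solutions are continuous viscosity solutions unless stated otherwise.

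The special Lagrangian equation is $F(D^2u)=\theta$. Harvey and Lawson [HL1] proved that its Dirichlet problem on a ball is uniquely solvable for all continuous data and all $|\theta|<n\pi/2$.

### Previous results

For $|\theta|\ge(n-2)\pi/2$, solutions are analytic, by the estimates of Warren–Yuan [WaY] and Wang–Yuan [WY2].

The remaining phases are called subcritical. For these, Nadirashvili–Vlăduţ [NV] and Wang–Yuan [WY1] found singular $C^{1,\alpha}$ solutions. Mooney and Savin [MS] found Lipschitz solutions that are not $C^1$, and such solutions exist for every subcritical phase [MSh]. Mooney and Savin left open **whether viscosity solutions necessarily have locally bounded gradient**.

The best results I know on this question are the following.

* Fan, Li and Wang [FLW] showed that, for every subcritical phase, there is no interior gradient or Hölder estimate in terms of $\operatorname{osc}u$.
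* Li and Wei [LW] proved a Lipschitz estimate for $n=3$ under the sharp smallness condition $\operatorname{osc}_{B_1}u<\sec\theta$. Their algebra is specific to dimension three. For $n\ge4$ and $\theta=0$ they conjectured an estimate below the height $\tan\frac{\pi}{2(n-1)}$, and left its sharpness open.
* For a variable phase $\psi(x)\ge(n-2)\pi/2$, gradient estimates are known when $\psi\in C^2$ (Bhattacharya–Mooney–Shankar [BMS]) and, for $n\geq 3$, when $\psi$ is Lipschitz (Chen–Zhou–Zhu [CZZ]).

### New results

Consider the viscosity inequalities
$$\theta_-\le F(D^2u)\le\theta_+,\qquad \gamma:=\pi-(\theta_+-\theta_-)>0, \tag{1}$$
where $\theta_-\le\theta_+$ are constants. For $u\in C(\Omega)$ write
$$\omega_u(\delta)=\sup\{|u(x)-u(y)|:x,y\in\Omega,\ |x-y|\le\delta\},$$
and let $\Omega_r=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>r\}$.

**Theorem A.** *Every solution of (1) in an open set $\Omega\subset\mathbb R^n$ is locally Lipschitz. More precisely, let $m>0$ satisfy $2(n-1)\arctan m<\gamma$. There is $N=N(n,\gamma,m)$ such that, for all $R,\delta>0$,*
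$$\omega_u(\delta)\le mR^2\quad\Longrightarrow\quad \|Du\|_{L^\infty(\Omega_{R+\delta})}\le \frac{mR^2}{\delta}+N\delta. \tag{2}$$
*The Lipschitz conclusion can fail when $\theta_+-\theta_-=\pi$.*

In particular, every solution of $F(D^2u)=\psi(x)$ with $\psi$ continuous is locally Lipschitz. The oscillation of a solution does not control its gradient, but any modulus of continuity does.

The next statement proves the conjecture of Li and Wei and shows that their constant is optimal.

**Corollary B.** *Let $n\ge3$ and $m_n=\tan\frac{\pi}{2(n-1)}$. If $F(D^2u)=\theta$ in $B_1$ and $\operatorname{osc}u\le M<m_n$, then $|Du|\le C$ in $B_\rho$, where $C,\rho>0$ depend only on $n$ and $M$. For $\theta=0$ and any $M>m_n$, the solutions with $\operatorname{osc}_{B_1}u\le M$ are not equicontinuous at the origin.*

**Theorem C.** *If $u$ solves (1) in $B_r$ and $\theta_-\ge(n-2)\pi/2$, then*
$$\|Du\|_{L^\infty(B_{r/2})}\le 37\,\frac{\operatorname{osc}_{B_r}u}{r}+\frac{2nr}{\gamma}.$$

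This estimate is linear in the oscillation and requires no regularity of the phase. Applied on balls where $\operatorname{osc}\psi\le\pi/2$, it extends the gradient bounds of [BMS, CZZ] to all continuous $\psi$.

**Theorem D.** *Let $F(D^2u)=\theta$ in $\Omega\subset\mathbb R^n$, where either $n=3$, or $n=4$ and $\theta=0$. Then $Du\in BV_{\rm loc}(\Omega)$, and $u$ is real analytic outside a relatively closed set of Lebesgue measure zero.*

This was known for semiconvex solutions, where it follows from the theorems of Alexandrov and Savin (see [F]). One cannot replace $BV$ by $W^{1,1}$, because the Mooney–Savin example is not in $W^{2,1}$ [F].

I do not prove Theorem D in the other subcritical cases. For smooth solutions, however, there is a second-order estimate in all dimensions.

**Theorem E.** *If $u\in C^\infty(B_1)$ satisfies (1) and $|Du|\le L$, then*
$$\int_{B_{1/2}}V(D^2u)\le C(n,\gamma)(1+L)^{(n+1)^2}.$$

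The integral is the area of the gradient graph, and it dominates $\int_{B_{1/2}}|D^2u|$. By Theorem A, interior area and $W^{2,1}$ bounds for smooth solutions therefore follow from a modulus of continuity.

### The idea

The key observation of Harvey and Lawson in [HL2] is that, at infinity, the phase counts negative eigenvalues. If $A$ is invertible with $q(A)$ negative eigenvalues, then
$$F(tA)\to\big(n-2q(A)\big)\frac\pi2\qquad(t\to\infty).$$
So one additional negative direction costs exactly π. They use this to determine boundary convexity. We use it in the interior. If the Lipschitz bound fails, a two-point maximum produces two Hessians separated by an additional, very negative direction. Lemma 1 shows that their phases then differ by almost π, however degenerate the equation is at those points.

The two-point method is due to Ishii and Lions [IL], and Li and Wei use nearly the same auxiliary function as we do. Their argument, with the oscillation replaced by $\omega_u(\delta)$, would give local Lipschitz continuity for $n=3$ and constant phase. Lemma 1 is what allows all dimensions and rough phases.

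## 2. The phase drops by π

**Lemma 1.** *Let $X,B$ be symmetric, $|e|=1$ and $N>0$. Suppose that*
$$X[\xi+\tau e]<B[\xi]-N\tau^2\qquad\text{for all }(\xi,\tau)\in(\mathbb R^n\times\mathbb R)\setminus\{0\}. \tag{3}$$
*Then $B[e]>N$ and*
$$F(B)-F(X)\ge2\arctan(2N)\ge\pi-\frac1N.$$

*Proof.* Taking $\xi=-e$ and $\tau=1$ gives $b:=B[e]-N>0$. Taking $\xi=z-\tau e$ gives
$$X[z]\le B[z]-2\tau\langle Be,z\rangle+b\tau^2.$$
Minimizing in $\tau$, we obtain
$$X\le B_1:=B-b^{-1}Be\otimes Be\le B.$$

Choose orthonormal coordinates in which $B=\operatorname{diag}(\lambda_j)$, and write $e=(e_1,\dots,e_n)$. The determinant formula for a rank-one perturbation and the identity $\frac{i\lambda^2}{1+i\lambda}=\lambda-\frac{\lambda}{1+i\lambda}$ give
$$\frac{\det(I+iB_1)}{\det(I+iB)}=1-\frac1b\sum_je_j^2\frac{i\lambda_j^2}{1+i\lambda_j}=\frac{\zeta-N}{b},\qquad \zeta:=\sum_je_j^2\frac{\lambda_j}{1+i\lambda_j}.$$

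For real $\lambda$ we have $\big|\frac{\lambda}{1+i\lambda}+\frac i2\big|=\frac12$. Since $\sum e_j^2=1$, the number $\zeta-N$ lies in the closed disc of radius $\frac12$ centred at $-N-\frac i2$. The points of this disc have arguments between $-\pi$ and $-\pi+2\arctan\frac1{2N}=-2\arctan(2N)$. Hence
$$F(B_1)-F(B)\in[-\pi,-2\arctan(2N)]+2\pi\mathbb Z.$$
The left side is nonpositive, so it is at most $-2\arctan(2N)$. Finally, $F(X)\le F(B_1)$. ∎

We use the theorem on sums [CIL, Theorem 3.2] in the following form. Suppose that $u$ solves (1) and that $u(x)-u(y)-\Phi(x,y)$ has an interior local maximum at a point near which $\Phi$ is $C^2$. Let $H$ be the Hessian of $\Phi$ there. Then for each $\varepsilon>0$ there are symmetric $X,Y$ with
$$F(X)\ge\theta_-,\qquad F(Y)\le\theta_+,\qquad \operatorname{diag}(X,-Y)\le H+\varepsilon H^2.$$

**Lemma 2.** *Let $u$ solve (1) in $\Omega$. Let $R,\delta,\omega,N>0$, with $\omega_u(\delta)\le\omega$, and let $\kappa>2\omega/R^2$. Put $L=\omega/\delta+N\delta$. Then at least one of the following holds.*

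(a) *$|u(x)-u(y)|\le L|x-y|$ for all $x,y\in\Omega_{R+\delta}$ with $|x-y|\le\delta$.*

(b) *There is a symmetric matrix $B$ with*
$$\lambda_{\max}(B)>N,\qquad F(B)\ge\theta_-+\pi-\frac1N,\qquad F(B)-F(B-\kappa I)\ge\gamma-\frac1N. \tag{4}$$

*Proof.* Suppose (a) fails. Then $u(x_1)-u(x_0)>L|x_1-x_0|$ for some $x_0,x_1\in\Omega_{R+\delta}$ with $|x_1-x_0|\le\delta$.

Put $\phi(s)=Ls-Ns^2$. Then $0\le\phi(s)\le Ls$ on $[0,\delta]$, and $\phi(\delta)=\omega$. On the compact set $\{|y-x_0|\le R,\ |x-y|\le\delta\}\subset\Omega\times\Omega$, consider
$$Z=u(x)-u(y)-\Phi(x,y),\qquad \Phi=\phi(|x-y|)+\frac{\omega}{R^2}|y-x_0|^2.$$
We have $Z\le0$ if $x=y$, if $|x-y|=\delta$, or if $|y-x_0|=R$. On the other hand, $Z(x_1,x_0)>0$. So $Z$ has an interior maximum at a point $(\bar x,\bar y)$ with $\bar x\ne\bar y$.

Let $e=(\bar x-\bar y)/|\bar x-\bar y|$. Along the line $(\bar x+t(\xi+\tau e),\ \bar y+t\xi)$ we have $|x-y|=|\bar x-\bar y|+t\tau$ for small $t$. Therefore
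$$H[(\xi+\tau e,\xi)]=\frac{2\omega}{R^2}|\xi|^2-2N\tau^2.$$
For small $\varepsilon$, the theorem on sums gives
$$X[\xi+\tau e]-Y[\xi]<\kappa|\xi|^2-N\tau^2\qquad\text{for all }(\xi,\tau)\ne0.$$
This is (3) with $B=Y+\kappa I$. Lemma 1, together with $F(X)\ge\theta_-$ and $F(Y)\le\theta_+$, gives (4). ∎

## 3. The gradient estimates

**Proof of Theorem A.** Fix $\kappa>2m$ with $2(n-1)\arctan(\kappa/2)<\gamma$, and apply Lemma 2 with $\omega=mR^2$. For every real $\lambda$,
$$\arctan\lambda-\arctan(\lambda-\kappa)\le2\arctan(\kappa/2).$$
In case (b), we use this for the $n-1$ smallest eigenvalues of $B$, and $\lambda_{\max}(B)>N$ for the last one. This gives
$$\gamma-\frac1N\le 2(n-1)\arctan\frac\kappa2+\frac\pi2-\arctan(N-\kappa).$$
The inequality is false for large $N=N(n,\gamma,m)$. So (a) holds, which proves (2).

Now let $K\subset\Omega$ be compact. Choose an open set $\Omega'\Subset\Omega$ and $R>0$ with $K\subset\Omega'_{2R}$. Since $u$ is uniformly continuous on $\Omega'$, the hypothesis of (2) holds there for some $\delta\le R$. Thus $u$ is locally Lipschitz.

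For sharpness, write $x=(x',x_n)$ and let $u=g(x_n)+\frac a2|x'|^2$, where $g$ is any continuous function. If $A'$ is the upper left $(n-1)\times(n-1)$ block of $A$, eigenvalue interlacing gives $|F(A)-F(A')|<\pi/2$. The Hessian of a test function has $A'\ge aI$ when it touches $u$ from above, and $A'\le aI$ when it touches from below. So $u$ satisfies both viscosity inequalities with $\theta_\pm=(n-1)\arctan a\pm\pi/2$. ∎

**Proof of Corollary B.** We may assume $M>0$. For $M<m_n$, apply (2) with
$$\gamma=\pi,\qquad m=\tfrac12(M+m_n),\qquad R=\sqrt{M/m},\qquad \delta=\tfrac12(1-R).$$
This gives the estimate with $\rho=\delta$.

For $M>m_n$, let $u_k$ be the solution of $F(D^2u_k)=0$ in $B_1$ with boundary values $g_k=\frac M2\sin(kx_n)$, given by [HL1]. Comparison with constants gives $\operatorname{osc}u_k\le M$. The smooth functions
$$g_k^\pm=g_k\pm\frac{m_n}2(1-|x'|^2)$$
have phase $\arctan(\partial_{nn}g_k)\mp\pi/2$. Hence $g_k^+$ is a strict supersolution and $g_k^-$ is a strict subsolution, so $g_k^-\le u_k\le g_k^+$. It follows that
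$$u_k\big(0,\tfrac{\pi}{2k}\big)-u_k\big(0,-\tfrac{\pi}{2k}\big)\ge M-m_n>0\qquad(k\ge2).\qquad∎$$

**Proof of Theorem C.** We may assume that $M=\operatorname{osc}_{B_r}u$ is positive and finite. Apply Lemma 2 with
$$R=\delta=r/4,\qquad \omega=M,\qquad \kappa=33M/r^2,\qquad N=4\kappa+5n/\gamma>1.$$
In case (b), $F(B)\ge n\pi/2-1/N$. So every eigenvalue of $B$ is at least $\cot(1/N)\ge N/2$, and $B-\kappa I\ge\frac N4I$. Then
$$\gamma-\frac1N\le F(B)-F(B-\kappa I)\le n\Big(\frac\pi2-\arctan\frac N4\Big)\le\frac{4n}N.$$
This contradicts $N>5n/\gamma$. So (a) holds, with $L=37M/r+5nr/(4\gamma)$. ∎

## 4. Proof of Theorem D

For $n=3$ and $|\theta|\ge\pi/2$, solutions are analytic [WaY, WY2]. We therefore assume that $n=3$ and $|\theta|<\pi/2$, or that $n=4$ and $\theta=0$.

We approximate $u$ by solutions of a double obstacle problem for the Laplacian. These keep enough of the equation to yield a Hessian bound. Let $\sigma_k$ denote the $k$-th elementary symmetric function of the eigenvalues.

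**Lemma 3.** *There is $C_0=C_0(\theta)\geq1$ such that*
$$(\operatorname{tr}A)\,(F(A)-\theta)\le0\quad\Longrightarrow\quad|A|\le C_0\,(2-\sigma_2(A)).$$

*Proof.* We first show that $|A|\le C_0(1-\sigma_2(A))$ when $F(A)=\theta$. Note that $V(A)\ge|A|$. For $n=3$, the claim follows from $1-\sigma_2=V\cos\theta$.

For $n=4$ and $\theta=0$ we have $1-\sigma_2+\sigma_4=V$, which settles the case $\sigma_4\le0$. If $\sigma_4>0$, the eigenvalues are $a\ge b>0>-d\ge-c$, with
$$\arctan a+\arctan b=\arctan c+\arctan d.$$
Replacing $A$ by $-A$ if necessary, assume $a\ge c$. Then $b\le d$, so
$$-\sigma_2=ac+bd+(a-c)(d-b)\ge ac.$$
Also $2\arctan c\ge\arctan a$. Thus either $a\le1$ or $c\ge\tan\frac\pi8>\frac25$. In both cases $|A|\le2a\le5(1-\sigma_2)$.

For general $A$, choose $t\in\mathbb R$ with $F(A-tI)=\theta$. The hypothesis gives $t\operatorname{tr}A\le0$, so
$$\sigma_2(A-tI)=\sigma_2(A)-(n-1)t\operatorname{tr}A+\tbinom n2t^2\ge\sigma_2(A)+3t^2.$$
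Hence $|A|\le C_0(1-\sigma_2(A)-3t^2)+2|t|\le C_0(2-\sigma_2(A))$. ∎

**Lemma 4.** *Let $U\Subset\Omega$ be a ball. There are $w_\varepsilon\in W^{2,2}_{\rm loc}(U)$, converging uniformly to $u$ as $\varepsilon\to0$, such that*
$$\int_U|Dw_\varepsilon|^2\le\int_U|Du|^2,\qquad \Delta w_\varepsilon\,\big(F(D^2w_\varepsilon)-\theta\big)\le0\quad\text{a.e.}$$

*Proof.* By Theorem A, $u$ is $L$-Lipschitz on a larger concentric closed ball $U'\subset\Omega$, for some $L>0$. Define
$$\underline u(x)=\max_{y\in U'}\Big(u(y)-\frac{|x-y|^2}{2\varepsilon}\Big)-L^2\varepsilon,\qquad \overline u(x)=\min_{y\in U'}\Big(u(y)+\frac{|x-y|^2}{2\varepsilon}\Big)+L^2\varepsilon.$$
Put $K=n/\varepsilon$. For small $\varepsilon$, the standard properties of sup- and inf-convolutions give the following near $\overline U$:

* $u-L^2\varepsilon\le\underline u<u<\overline u\le u+L^2\varepsilon$;
* $F(D^2\underline u)\ge\theta$ and $F(D^2\overline u)\le\theta$ in the viscosity sense;
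* $\Delta\underline u\ge-K$ and $\Delta\overline u\le K$ as distributions.

We use a penalization in the manner of Lewy and Stampacchia. Let $w$ minimize the convex functional
$$\int_U\tfrac12|Dv|^2+K(\underline u-v)_++K(v-\overline u)_+\qquad\text{over }v\in u+H^1_0(U).$$
Comparison with $v=u$ gives the energy bound. The penalty is $K$-Lipschitz in $v$, so $|\Delta w|\le K$. Hence $w\in C(\overline U)\cap W^{2,p}_{\rm loc}(U)$ for all $p<\infty$, and $w=u$ on $\partial U$.

On the open set $\{w<\underline u\}\Subset U$ we have $\Delta w=-K$. There $\underline u-w$ is subharmonic with zero boundary values, so the set is empty. In the same way $w\le\overline u$. Thus $|w-u|\le L^2\varepsilon$.

One-sided variations give $\Delta w\ge0$ on $\{w>\underline u\}$ and $\Delta w\le0$ on $\{w<\overline u\}$. Since $w\in W^{2,p}_{\rm loc}$ with $p>n$, it has a second-order Taylor expansion almost everywhere. At almost every point where $\Delta w<0$, the function $w$ therefore touches $\underline u$ from above, and $F(D^2w)\ge\theta$. Similarly, $F(D^2w)\le\theta$ at almost every point where $\Delta w>0$. ∎

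**Bounded variation.** For $w\in W^{2,2}_{\rm loc}(U)$ and $\eta\in C_c^\infty(U)$, integration by parts gives
$$2\int\eta\,\sigma_2(D^2w)=\int\big(D^2\eta[Dw]-\Delta\eta\,|Dw|^2\big).$$
For $\eta\ge0$, Lemmas 3 and 4 then give
$$\int\eta\,|D^2w_\varepsilon|\le C\Big(\int\eta+\|D^2\eta\|_\infty\int_U|Du|^2\Big),$$
with $C$ independent of $\varepsilon$. Letting $\varepsilon\to0$ shows that $D^2u$ is a locally finite measure.

**Partial regularity.** We use Savin's small perturbation theorem [S] in the following form. If $F(A)=\theta$, there is $c>0$ such that every solution of $F(A+D^2v)=\theta$ in $B_1$ with $|v|\le c$ is $C^{2,\alpha}$ in $B_{1/2}$. Such a solution is then analytic there by classical elliptic theory. Applying this requires uniform smallness, whereas the $BV$ bound gives only smallness in the mean.

*Step 1: smallness in the mean.* By the Calderón–Zygmund theorem [AFP, Theorem 3.83] and differentiation of measures, for almost every $x_0$ there are a vector $p$ and a symmetric matrix $A$ with
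$$\int_{B_r(x_0)}|Du-p-A(x-x_0)|=o(r^{n+1}),\qquad |D^2u-A\,dx|(B_r(x_0))=o(r^n).$$
Fix such a point. On $Q=(-4,4)^n$ put
$$v_r(x)=r^{-2}\big(u(x_0+rx)-r\,p\cdot x\big)-\tfrac12A[x]-c_r,$$
with $c_r$ chosen so that $\int_Qv_r=0$. Then $F(A+D^2v_r)=\theta$. By the Poincaré inequality,
$$\epsilon_r:=\int_Q(|v_r|+|Dv_r|)+|D^2v_r|(Q)\to0\qquad(r\to0).$$

*Step 2: smallness on a two-skeleton.* On the square $[-3,3]^2$, smooth functions satisfy $\max|v|\le C\int(|v|+|Dv|+|\partial_{12}v|)$. By Fubini's theorem and mollification, for each splitting of the coordinates as $(y,z)\in\mathbb R^2\times\mathbb R^{n-2}$,
$$\int_{[-3,3]^{n-2}}\ \max_{y\in[-3,3]^2}|v_r(y,z)|\,dz\le C\epsilon_r.$$
Fix $h\in(0,1)$ and average over translates of the cubical grid of side $h$. We find a translate such that $|v_r|\le Ch^{2-n}\epsilon_r$ on every two-dimensional face of every cube that meets $B_1$.

*Step 3: filling in the faces.* Choose $K>0$, independent of $r$ and $h$, such that
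$$(n-k)\frac\pi2+k\arctan(|A|-K)<-|\theta|\qquad\text{for }3\le k\le n. \tag{5}$$
This is possible because $(n-2k)\pi/2<-|\theta|$ in our cases.

Let $\Sigma$ be a $k$-face of one of these cubes, with $k\ge3$ and centre $x_\Sigma$. We claim that $G=v_r+\frac K2|x-x_\Sigma|^2$ attains its maximum over $\Sigma$ on the relative boundary $\partial\Sigma$.

Suppose not. Let $\Pi$ be the orthogonal projection onto the normal space of $\Sigma$. For large $T$, the function $G-T|\Pi(x-x_\Sigma)|^2$ attains its maximum over $\Sigma\times\overline B{}^{\,n-k}_h$ at an interior point. The subsolution property gives $F(A-KI+2T\Pi)\ge\theta$. But this matrix has at least $k$ eigenvalues that are at most $|A|-K$, contradicting (5).

The same argument applies to $-v_r$. Hence $\max_\Sigma|v_r|\le\max_{\partial\Sigma}|v_r|+Kh^2$. Induction on $k$ gives
$$\|v_r\|_{L^\infty(B_1)}\le Ch^{2-n}\epsilon_r+2Kh^2.$$

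Letting $r\to0$ and then $h\to0$ shows that $v_r\to0$ uniformly in $B_1$. Stability of viscosity solutions gives $F(A)=\theta$. Savin's theorem now shows that $u$ is analytic near $x_0$. So the open set on which $u$ is analytic has full measure. ∎

## 5. Proof of Theorem E

The area is controlled by the integral of $\det(I+iD^2u)$. We show that this integral is bounded by a small multiple of the area on a larger ball, plus a constant. The tool is the stability of persistence barcodes. Its use for curvature integrals goes back to Cohen-Steiner and Edelsbrunner [CE].

We need the following facts [CEH, PRSZ]. A Morse function $\varphi$ on a closed manifold has a barcode, which is a finite multiset of intervals $[b,d)$ with $d\le\infty$, each carrying a degree $j$. The finite endpoints correspond bijectively to the critical points. For a bar of degree $j$, the endpoint $b$ is the value at a critical point of index $j$, and a finite $d$ is the value at one of index $j+1$.

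If two Morse functions satisfy $\|\varphi-\tilde\varphi\|_\infty\le\varepsilon$, there is a degree-preserving partial matching of their bars. Matched bars have corresponding endpoints within $\varepsilon$, and unmatched bars have length at most $2\varepsilon$.

Put $S(\varphi)=\sum_{x\in\operatorname{Crit}\varphi}(-1)^{\operatorname{ind}x}\varphi(x)$. Summing over bars gives
$$|S(\varphi)-S(\tilde\varphi)|\le\|\varphi-\tilde\varphi\|_\infty\,\big(\#\operatorname{Crit}\varphi+\#\operatorname{Crit}\tilde\varphi\big). \tag{6}$$

For $f\in C_c^\infty(\mathbb R^k)$, define $E(f)=\frac1{k+1}\int f\det D^2f$. Since the cofactor matrix of a Hessian is divergence free,
$$\frac d{d\tau}\Big|_{\tau=0}E(f+\tau\eta)=\int\eta\det D^2f. \tag{7}$$
Differentiating $E(f(\lambda\,\cdot))=\lambda^kE(f)$ at $\lambda=1$ gives $\int(x\cdot Df)\det D^2f=kE(f)$. Therefore
$$E(f)=\int(f-x\cdot Df)\det D^2f. \tag{8}$$

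**Lemma 5.** *If $f,g\in C_c^\infty(B_2^k)$ and $|Df|,|Dg|\le\Lambda$, then*
$$|E(f)-E(g)|\le\|f-g\|_\infty\Big(\int|\det D^2f|+\int|\det D^2g|+C_k\Lambda^k\Big).$$

*Proof.* Take a smooth closed convex hypersurface of revolution $\Gamma\subset\mathbb R^k\times\mathbb R$ that contains $B_2^k\times\{0\}$ and is positively curved along its equator. Extend $f$ and $g$ by zero to $\Gamma$.

For $p\in\mathbb R^k\setminus\{0\}$, the critical points of $f_p=f-p\cdot x$ on $\Gamma$ are the solutions of $Df=p$ in $B_2^k$, together with two nondegenerate points on the equator. The same holds for $g_p=g-p\cdot x$, with the same two equatorial points. By Sard's theorem, both functions are Morse for almost every $p$.

The equatorial terms cancel in $S(f_p)-S(g_p)$. The area formula and (8) therefore give
$$\int_{|p|\le\Lambda}\big(S(f_p)-S(g_p)\big)\,dp=E(f)-E(g).$$
Now integrate (6), using $\int\#\{Df=p\}\,dp=\int|\det D^2f|$ and the same identity for $g$. ∎

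**Proof of Theorem E.** Assume $u(0)=0$, and put $\mathcal A(r)=\int_{B_r}V(D^2u)$. For $\frac12\le r<s\le\frac34$, choose standard cutoffs $\eta,\chi\in C_c^\infty(B_s;[0,1])$ with $\eta=1$ on $B_r$ and $\chi=1$ near $\operatorname{supp}\eta$. For $|\tau|\le1$, the functions $f_\tau=\chi u+\tau\eta$ satisfy
$$|f_\tau|+|Df_\tau|+|D^2f_\tau-\chi D^2u|\le\Lambda:=C(1+L)(s-r)^{-2}.$$
By the Cauchy–Binet formula, every minor of $D^2u$ is bounded by $V(D^2u)$. So every minor of $D^2f_\tau$ is bounded by $C\Lambda^nV(D^2u)\mathbf 1_{B_s}$.

Let $g_\tau$ be the mollification of $f_\tau$ at scale $h\le1$. Then
$$|f_\tau-g_\tau|\le\Lambda h,\qquad |g_\tau|,\,|Dg_\tau|\le\Lambda,\qquad |D^2g_\tau|\le C\Lambda/h.$$
On any affine $k$-plane $P$ parallel to a coordinate plane, Lemma 5 gives
$$|E(f_\tau|_P)|\le C\Lambda^{n+1}\Big(h\int_{P\cap B_s}V(D^2u)+h^{-n}\Big)\qquad(|\tau|\le1).$$

The function $\tau\mapsto E(f_\tau|_P)$ is a polynomial of degree at most $n+1$. So its derivative at $0$ obeys the same bound, with a larger $C$. By (7), that derivative is $\int_P\eta\det D^2(u|_P)$.

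Integrate over the parallel planes that meet $B_1$, and sum over all principal minors. This yields
$$\Big|\int\eta\det(I+iD^2u)\Big|\le C\Lambda^{n+1}\big(h\,\mathcal A(s)+h^{-n}\big).$$
On the other hand, with $\theta_0=\frac12(\theta_-+\theta_+)$, condition (1) gives
$$\operatorname{Re}\big(e^{-i\theta_0}\det(I+iD^2u)\big)\ge\sin(\gamma/2)\,V(D^2u).$$
Hence $\mathcal A(r)\le C_1\Lambda^{n+1}(h\,\mathcal A(s)+h^{-n})$, where $C_1=C_1(n,\gamma)\geq1$.

Put $q=(n+1)^2$, $\epsilon=\frac12 4^{-q}$ and $h=\epsilon/(C_1\Lambda^{n+1})$. With $r_j=\frac34-2^{-j-2}$ we obtain
$$\mathcal A(r_j)\le\epsilon\,\mathcal A(r_{j+1})+C\,4^{qj}(1+L)^q.$$
Since $\mathcal A(3/4)<\infty$, iteration gives $\mathcal A(1/2)\le2C(1+L)^q$. ∎
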